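# A down-up chain on lattice animals mixes in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical Monte Carlo chain for polyominoes, lattice animals and lattice trees, which deletes one cell and inserts another. We prove that on animals with $n$ cells it mixes in $n^{O(\log n)}$ steps, in every dimension and from every initial state. For the associated grand canonical dynamics we show that the spectral gap is positive exactly when the fugacity is subcritical, and we bound the rate at which it closes. No hypothesis on critical exponents is used. The proofs equip each animal with an ordered spanning tree, along which it can be grown so that the missing part always has logarithmically many pieces. We conjecture, but do not prove, that the mixing time is polynomial.

## 1. Introduction

Fix $d\ge2$. The *cells* of $\mathbb Z^d$ are either its sites or its nearest-neighbour bonds. Two sites are adjacent if they are at distance $1$, and two bonds are adjacent if they share an endpoint. A finite, non-empty, connected set of cells is called a *site animal* or a *bond animal*, respectively. Site animals in $\mathbb Z^2$ are *polyominoes*, and bond animals without cycles are *lattice trees*. For any of these classes, let $\mathcal A_n$ be the set of animals with $n$ cells, up to translation. There is a natural Markov chain on $\mathcal A_n$ whose transitions have two parts:

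- *Down-step:* Choose a uniform cell. Remove it if the remaining cells form an animal, and otherwise abandon the transition.
- *Up-step:* Add a cell chosen uniformly among those whose addition gives an animal.

Chains with these moves were used for site animals by Peters, Stauffer, Hölters and Loewenich [17], and for branched polymers by Seitz and Klein [20]. See [11, 23] for later algorithms and for numerical work on equilibration times. Irreducibility is easy to check, but we know of no subexponential bound on the mixing time in the literature.

Leaf-moving chains on trees without self-avoidance are much better understood. For the chain on cladograms introduced by Aldous [1], the relaxation time [19] and the mixing time [8] are of order $n^2$. Polynomial bounds for plane trees are given in [5, 6]. These arguments rely on exact enumeration, or on a way of growing a uniform tree one leaf at a time. Neither is available for lattice animals.

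The closest results with self-avoidance concern the Berretti–Sokal chain [3], which adds or removes the last step of a self-avoiding walk. Sokal and Thomas [22] proved that it has a spectral gap at subcritical fugacity; see also [15, 18]. The mechanism is that the continuation of a walk is a single walk. The continuation of an animal can be a forest with arbitrarily many components, so this argument does not carry over. For animals, Blanca, Cannon and Perkins [4] give a percolation-based sampler that works below the critical fugacity of the regular tree of the same degree. For polyominoes this threshold is $4/27$, while the critical fugacity is about $0.246$.

We work with *admissible weights* $w$, defined in Section 2.2. An *animal* then means a set of positive weight. The examples include the uniform measures on site animals, bond animals, lattice trees, site trees and simply connected polyominoes, as well as models with contact repulsion or branching activities. Write
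$$Z_n=\sum_{A\in\mathcal A_n}w(A),\qquad \pi_n(A)=\frac{w(A)}{Z_n}.$$
For an animal $S$, let $\operatorname{ins}(S)$ be the set of cells $c\notin S$ such that $S+c:=S\cup\{c\}$ is an animal. Throughout, $C$ is a finite constant that depends only on $d$ and $w$ and may change from line to line.

**Definition 1.1** (Down-up chain). Fix $n\ge2$. The *down-up chain* on $\mathcal A_n$ has the following transition kernel $K_n$.

(i) Given $A$, select $c\in A$ uniformly and set $S=A\setminus\{c\}$.

(ii) If $S$ is not an animal, stay at $A$.

(iii) Otherwise move to $S+c'$, where $c'\in\operatorname{ins}(S)$ is chosen with probability proportional to $w(S+c')$.

**Theorem 1.2.** *Let $d\ge2$ and let $w$ be admissible. For every $n\ge2$, the down-up chain is reversible with respect to $\pi_n$ and has relaxation time at most $n^{5\log_2n+C}$. Moreover, for all $A\in\mathcal A_n$ and $0<\delta\le1/2$,*
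$$\|K_n^m(A,\cdot)-\pi_n\|_{\mathrm{TV}}\le\delta\qquad\text{whenever}\qquad m\ge n^{5\log_2n+C}\log(1/\delta).$$

By comparison of Dirichlet forms, the relaxation bound passes to any $\pi_n$-reversible chain that performs each single-cell move with at least inverse polynomial probability.

We next allow the size to vary, as in the algorithm of Glaus [9]. The growth constant $\lambda=\lim Z_n^{1/n}$ exists by Lemma 2.5, and we set $z_c=1/\lambda$. Whenever $G(z)=\sum_{n\ge1}Z_nz^n$ is finite, define a probability measure on $\mathcal A=\bigcup_{n\ge1}\mathcal A_n$ by
$$\mu_z(A)=\frac{z^{|A|}w(A)}{G(z)}.$$

**Definition 1.3** (Grand canonical chain). Fix $z>0$. The *grand canonical chain* is the continuous-time chain on $\mathcal A$ in which, for each animal $S$ and each $c\in\operatorname{ins}(S)$, the moves $S\to S+c$ and $S+c\to S$ have respective rates
$$\min\Big\{1,\frac{z\,w(S+c)}{w(S)}\Big\}\qquad\text{and}\qquad\min\Big\{1,\frac{w(S)}{z\,w(S+c)}\Big\}.$$

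The total jump rate is at most linear in the size, so the chain does not explode. If $G(z)<\infty$ it is reversible with respect to $\mu_z$, and we denote its spectral gap by $\operatorname{gap}(z)$.

**Theorem 1.4.** *Let $d\ge2$, let $w$ be admissible, and suppose $G(z)<\infty$. Then $\operatorname{gap}(z)>0$ if and only if $z<z_c$. For $z=(1-\varepsilon)z_c$ with $\varepsilon>0$ sufficiently small,*
$$\exp\big(-C\log^2(1/\varepsilon)\big)\le\operatorname{gap}(z)\le C\varepsilon\log^4(1/\varepsilon).$$

This settles for which fugacities the dynamics converges exponentially fast in $L^2$, and extends the theorem of Sokal and Thomas from walks to branched objects. Theorem 1.2, on the other hand, stops short of the bound that we expect.

**Conjecture.** For uniform site animals, bond animals and lattice trees in any dimension, the down-up chain mixes in polynomial time.

The main technique is a growth order adapted to the animal. We give the animal a spanning tree, order the subtrees at each branch point by size, and add cells depth first, keeping the largest subtree for last. When $r$ cells are missing, they form at most $\log_2(2r)$ pieces. Furthermore, the attachment point of each piece lies within a distance of the next one that is bounded by the size of the piece. So a partial animal, together with its next cell, has at most $e^{C\log^2(2r)}\lambda^r$ weighted completions, whatever its own size and shape.

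Several ingredients are borrowed. We use the canonical path method [7, 12]. Paths that shrink one object while growing another appear in [5, 6]. The preference for the largest subtree is that of heavy path decomposition [21], and orderings of trees with small cutwidth were applied to Glauber dynamics in [2]. Concatenation of animals is due to Klarner [13] and Klein [14]. Janse van Rensburg [10] obtained bounds with a loss of the form $e^{C\log^2n}$ on the number of lattice trees.

Section 2 collects notation and examples. Section 3 constructs the growth order, and Section 4 proves the bound on completions. Theorems 1.2 and 1.4 are proved in Sections 5 and 6, respectively.

## 2. Preliminaries

### 2.1. Concatenation

Every cell is adjacent to $\Delta$ others, where $\Delta=2d$ for sites and $\Delta=4d-2$ for bonds. Distances between cells refer to this adjacency. We order sites lexicographically, and order bonds lexicographically by their midpoints. A sum over $\mathcal A_n$ runs over one representative of each translation class. Note that no finite non-empty set of cells is fixed by a non-zero translation.

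**Definition 2.1** (Concatenation). Let $A$ and $B$ be finite, non-empty, connected sets of cells.

- For sites, the *first cell* and *last cell* of a set are its smallest and largest site. Translate $B$ so that its first cell is the last cell of $A$ plus $(1,0,\dots,0)$.
- For bonds, the *first cell* of a set is its smallest bond among those containing its smallest vertex. The *last cell* is its largest bond among those containing its largest vertex. Translate $B$ so that its smallest vertex is the largest vertex of $A$.

The *concatenation* $A\oplus B$ is the union of $A$ and this translate of $B$.

**Lemma 2.2.** *Suppose $B$ is placed as in Definition 2.1.*

(i) *The set $A\oplus B$ is connected, and every cell of $A$ precedes every cell of $B$. For sites, there is exactly one adjacent pair in $A\times B$. For bonds, $A$ and $B$ have exactly one vertex in common.*

(ii) *Let $A'\subseteq A$ contain the last cell of $A$, let $B'\subseteq B$ contain the first cell of $B$, and let both be connected. Then $A'\cup B'=A'\oplus B'$.*

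*Proof.* For sites, the first coordinates in $B$ all exceed those in $A$. An adjacent pair therefore has the form $(a,a+e_1)$. Since $a$ is at most the last cell of $A$, the site $a+e_1$ is at most the first cell of $B$, and equality must hold.

For bonds, let $x$ be the identified vertex. All vertices of $A$ are at most $x$, and all vertices of $B$ are at least $x$. The midpoint of a bond lies strictly between its endpoints. This proves (i).

For (ii), the sets $A'$ and $B'$ contain the extreme sites or vertices that determine the placement. ∎

In particular, $A$ and $B$ can be recovered up to translation from $A\oplus B$ and $|A|$.

### 2.2. Admissible weights

A *spanning tree* of a connected set of cells is a spanning tree of its adjacency graph. We identify a subtree with its set of cells.

**Definition 2.3** (Admissible weight). Let $w\ge0$ be a translation invariant function on finite, non-empty, connected sets of cells, equal to $1$ on single cells. Call $A$ an *animal* if $w(A)>0$. We say that $w$ is *admissible* if the following hold for some $\kappa\ge1$.

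- **(W1)** Every animal has a spanning tree, called its *skeleton*, all of whose subtrees are animals. For any two subtrees $T,T'$ of the skeleton with exactly one common cell, $w(T\cup T')\le\kappa\,w(T)w(T')$.
- **(W2)** For all animals $A$ and $B$, $w(A)w(B)\le\kappa\,w(A\oplus B)$.
- **(W3)** For every animal $S$ and $c\in\operatorname{ins}(S)$, $\kappa^{-1}\le w(S+c)/w(S)\le\kappa$.

We fix a skeleton for every animal, compatibly with translations. We also put $w(\emptyset)=Z_0=1$.

**Proposition 2.4.** *The following weights are admissible.*

(i) *The indicators of site animals, bond animals, lattice trees and site trees. Here a site tree is a site animal whose adjacency graph is a tree.*

(ii) *The indicator of those polyominoes for which the union of the closed unit squares centred at the cells has simply connected interior.*

(iii) *On site animals, $w(A)=e^{-\beta e(A)}$, where $\beta\ge0$ and $e(A)$ is the number of adjacent pairs in $A$.*

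(iv) *On lattice trees, $w(A)=\phi(1)^{-2}\prod_x\phi(\deg_Ax)$, where $x$ runs over the vertices of $A$ and $\phi$ is any positive function.*

*Proof.* (i) These classes are closed under taking connected subsets, so any spanning tree is a skeleton. They are closed under concatenation by Lemma 2.2(i). Thus $\kappa=1$ works.

(ii) Consider the graph whose vertices are the maximal vertical segments of a polyomino, with two segments joined if they contain adjacent cells. The interior of the polyomino consists of one open rectangle for each segment, glued along one open interval for each edge. It is therefore simply connected exactly when this graph is a tree.

As skeleton, take all vertical adjacencies and one horizontal adjacency for each edge of this tree. A subtree of the skeleton meets each segment in an interval, and the non-empty intervals are its own maximal vertical segments. Its segment graph is a connected subgraph of a tree, hence a tree. Concatenation joins two segment trees by a single edge. Again $\kappa=1$ works.

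(iii) If $T$ and $T'$ share one cell, then $e(T\cup T')\ge e(T)+e(T')$. Concatenation creates one adjacent pair, and inserting a cell creates at most $2d$.

(iv) The intersection of two connected subgraphs of a tree is connected. So two connected sets of bonds of a lattice tree that share exactly one bond share exactly two vertices. Hence in each of (W1)–(W3) the weights being compared differ in a bounded number of factors $\phi(j)^{\pm1}$ with $1\le j\le2d$. ∎

**Lemma 2.5.** *For all $m,n\ge1$,*
$$Z_mZ_n\le\kappa Z_{m+n}\qquad\text{and}\qquad Z_{n+1}\le\Delta\kappa\,nZ_n.\tag{1}$$
*The limit $\lambda=\lim Z_n^{1/n}$ exists in $(0,\infty)$, and $Z_n\le\kappa\lambda^n$.*

*Proof.* Concatenation maps $\mathcal A_m\times\mathcal A_n$ injectively into $\mathcal A_{m+n}$, so (W2) gives the first inequality. Deleting a leaf of the skeleton shows that each animal of size $n+1$ has the form $S+c$ with $S$ an animal of size $n$. Since $|\operatorname{ins}(S)|\le\Delta n$, the second inequality follows from (W3).

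Deleting leaves repeatedly also gives
$$\kappa^{-n}\le w(A)\le\kappa^n\qquad(A\in\mathcal A_n).\tag{2}$$
A walk around the skeleton encodes the animal, so $|\mathcal A_n|\le d\Delta^{2n}$. The last assertions follow from Fekete's lemma, applied to the supermultiplicative sequence $Z_n/\kappa$. ∎

### 2.3. Reversible chains

Consider a chain that is reversible with respect to a probability measure $\pi$ and has transition probabilities or rates $q(x,y)$. Its *Dirichlet form* is
$$\mathcal E(f)=\frac12\sum_{x,y}\pi(x)q(x,y)\big(f(x)-f(y)\big)^2 .$$
The *spectral gap* is the infimum of $\mathcal E(f)/\operatorname{Var}_\pi f$ over non-constant $f\in L^2(\pi)$, and the *relaxation time* $t_{\mathrm{rel}}$ is its inverse. If the chain is finite and its kernel $K$ is positive semidefinite on $L^2(\pi)$, then
$$\|K^m(x,\cdot)-\pi\|_{\mathrm{TV}}\le\pi(x)^{-1/2}e^{-m/t_{\mathrm{rel}}};\tag{3}$$
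see [16, Chapter 12].

## 3. An ordered growth process

A *rooting rule* selects a cell of every animal, compatibly with translations. Fix such a rule, and root each skeleton at the selected cell. For a cell $v$ of an animal, let $T_v$ consist of $v$ and its descendants.

**Definition 3.1** (Ordered growth). Let $A$ be an animal with $n$ cells. Arrange the children $u$ of each cell by increasing $|T_u|$, breaking ties lexicographically. List the cells as $c_1,\dots,c_n$ in depth-first order: the list for $T_v$ is $v$ followed by the lists for the subtrees of its children, in the chosen order. Set
$$A_j=\{c_1,\dots,c_j\},\qquad 0\le j\le n.$$

Every cell is listed after its parent. So for $j\ge1$ the set $A_j$ is a subtree containing the root, and it is an animal by (W1). We now describe what remains to be added to it.

**Definition 3.2** (Buds and bushes). Fix $1\le j<n$. A *bud* is a cell $v\in A_j$ that has a child outside $A_j$. Its *bush* is the subtree
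$$\{v\}\cup\bigcup\{T_u:\ u\text{ is a child of }v,\ u\notin A_j\}.$$

The bushes are pairwise disjoint, and each meets $A_j$ only in its bud. Together with $A_j$ they cover $A$.

**Lemma 3.3.** *Fix $1\le j<n$ and put $r=n-j$. The buds can be enumerated as $v_1,\dots,v_k$, with bushes $P_1,\dots,P_k$ and $b_i=|P_i|-1$, so that the following hold with $v_{k+1}:=c_{j+1}$.*

(i) *We have $b_1+\dots+b_k=r$ and $1\le b_i\le r2^{1-i}$. In particular, $1\le k\le\log_2(2r)$.*

(ii) *For $1\le i\le k$, the distance between $v_i$ and $v_{i+1}$ is at most $b_i$.*

(iii) *We have $w(A)\le\kappa^k\,w(A_j)\prod_{i=1}^kw(P_i)$.*

*Proof.* Each $T_v$ occupies an interval of the list $c_1,\dots,c_n$. If $v$ is a bud, this interval contains an index at most $j$ and an index greater than $j$, so $c_{j+1}\in T_v$. All buds are therefore ancestors of $c_{j+1}$, and we enumerate them starting from the one closest to the root. The parent of $c_{j+1}$ is a bud, so it equals $v_k$. As $b_k\ge1$, this gives (ii) for $i=k$.

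Now fix $i<k$. Let $u$ be the child of $v_i$ with $v_{i+1}\in T_u$, and let $u'$ be a child of $v_i$ outside $A_j$. Since $u\in A_j$, the child $u$ is listed before $u'$. By the ordering of the children,
$$b_i\ge|T_{u'}|\ge|T_u|.\tag{4}$$
The path in the skeleton from $v_i$ to $v_{i+1}$ lies in $T_u$ after its first cell. So its length is at most $|T_u|$, and (ii) follows from (4).

The set $T_u$ also contains $P_{i+1},\dots,P_k$. Hence (4) gives $b_i\ge b_{i+1}+\dots+b_k$, that is,
$$b_{i+1}+\dots+b_k\le\tfrac12(b_i+\dots+b_k).$$
The sets $P_i\setminus\{v_i\}$ partition $A\setminus A_j$, so the full sum is $r$. Then (i) follows by induction on $i$.

For (iii), attach the bushes to $A_j$ one at a time and apply (W1) at each step. ∎

## 4. Counting the completions of an animal

Both theorems rest on the next estimate. Its first bound does not involve the size of $S$, which is essential for the grand canonical chain. The constants in this section do not depend on the rooting rule.

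**Proposition 4.1.** *Fix an animal $S$ with $j$ cells, a cell $c\in\operatorname{ins}(S)$ and $r\ge1$. Put $n=j+r$. Let $M(S,c,r)$ be the total weight of the animals $A$ with $|A|=n$, $A_j=S$ and $A_{j+1}=S+c$. Then*
$$M(S,c,r)\le\min\big\{e^{C\log^2(2r)},\ n^{\frac52\log_2n+C}\big\}\;w(S)\,Z_r.$$

*Proof.* Such an animal is determined by $S$ and its bushes. We sum over the number $k$ of bushes, then over $b_1,\dots,b_k$, then over the buds, and finally over the bushes themselves.

The positions of adjacent cells differ by at most $1$ in each coordinate, where the position of a bond is its midpoint. So for $x\ge1$, the number of cells of $S$ within distance $x$ of a given cell is at most
$$N(x):=\min\{n,\ d(3x)^d\}.$$
Starting from $v_{k+1}=c$, choose $v_k,v_{k-1},\dots,v_1$ in turn. By Lemma 3.3(ii) there are at most $\prod_iN(b_i)$ possibilities.

A translation class of size $b+1$ has at most $b+1$ representatives containing a given cell. By (1), the total weight of the animals of size $b_i+1$ containing $v_i$ is therefore at most
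$$(b_i+1)Z_{b_i+1}\le2\Delta\kappa\,b_i^2Z_{b_i}.$$
Also by (1), we have $\prod_iZ_{b_i}\le\kappa^kZ_r$.

Put $\ell=\log_2(2r)\ge1$ and $x_i=2^{\ell-i}$. By Lemma 3.3(i), $k\le\ell$ and $b_i$ is one of at most $x_i$ integers in $[1,x_i]$. Combining these counts with Lemma 3.3(iii) gives
$$M(S,c,r)\le w(S)Z_r\sum_{1\le k\le\ell}\ \prod_{i=1}^k2\Delta\kappa^3\,x_i^3\,N(x_i).\tag{5}$$

For $k\le\ell$ we have $\sum_{i=1}^k(\ell-i)\le\ell^2/2$, and hence $\prod_{i=1}^kx_i\le2^{\ell^2/2}$. Using each of the two terms in the definition of $N$, we see that the sum in (5) is at most each of
$$\ell\,(2d3^d\Delta\kappa^3)^\ell\,2^{(d+3)\ell^2/2}\qquad\text{and}\qquad\ell\,(2\Delta\kappa^3n)^\ell\,2^{3\ell^2/2}.$$
The first is at most $e^{C\log^2(2r)}$. Since $n\ge2$ and $\ell\le1+\log_2n$, the second is at most $n^{\frac52\log_2n+C}$. ∎

**Corollary 4.2.** *There is a constant $C_0\ge0$ such that the following holds with $R_n=n^{\frac52\log_2n+C_0}$. Let $n\ge2$ and $0\le j<n$, and let $S$ be an animal with $j$ cells, or the empty set if $j=0$. Then*
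$$\sum_{\substack{A\in\mathcal A_n\\ A_j\text{ is a translate of }S}}w(A)\le R_n\,w(S)\,Z_{n-j}.$$

*Proof.* For $j=0$ the left-hand side is $Z_n$. For $j\ge1$, each class in the sum has exactly one representative with $A_j=S$. Now sum Proposition 4.1 over the at most $\Delta n$ cells $c\in\operatorname{ins}(S)$. ∎

We will also need a lower bound on $Z_n$. For uniform lattice trees it is due to Janse van Rensburg [10].

**Corollary 4.3.** *For all $n\ge1$, we have $Z_n\ge\lambda^ne^{-C\log^2(2n)}$.*

*Proof.* Apply Corollary 4.2 to animals of size $2n$ with $j=n$, and sum over $S\in\mathcal A_n$. This gives $Z_{2n}\le R_{2n}Z_n^2$. By iteration,
$$2^{-k}\log Z_{2^kn}\le\log Z_n+\sum_{i=1}^k2^{-i}\log R_{2^in}\le\log Z_n+C\log^2(2n).$$
As $k\to\infty$, the left-hand side tends to $n\log\lambda$. ∎

## 5. Mixing of the down-up chain

Fix $n\ge2$ and $f:\mathcal A_n\to\mathbb R$. For an animal $S$ with $n-1$ cells, set
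$$W(S)=\sum_{c\in\operatorname{ins}(S)}w(S+c),\qquad D(S)=\max_{c,c'\in\operatorname{ins}(S)}|f(S+c)-f(S+c')|.$$
Here $\operatorname{ins}(S)$ is non-empty by (W2).

**Lemma 5.1.** *The kernel $K_n$ is reversible with respect to $\pi_n$ and positive semidefinite. Its Dirichlet form satisfies*
$$\mathcal E_n(f)\ge\frac1{\Delta\kappa^3n^2Z_n}\sum_{S\in\mathcal A_{n-1}}w(S)D(S)^2.\tag{6}$$

*Proof.* Up to translation, the pairs $(A,c)$ with $c\in A$ and $A\setminus\{c\}$ an animal correspond bijectively to the pairs $(S,c)$ with $c\in\operatorname{ins}(S)$. Let $a(A)$ be the probability that a transition from $A$ stops at step (ii) of Definition 1.1. Then for any $g:\mathcal A_n\to\mathbb R$,
$$\langle f,K_ng\rangle_{\pi_n}=\langle af,g\rangle_{\pi_n}+\frac1{nZ_n}\sum_{S\in\mathcal A_{n-1}}\frac1{W(S)}\Big(\sum_cw(S+c)f(S+c)\Big)\Big(\sum_{c'}w(S+c')g(S+c')\Big),$$
where $c$ and $c'$ run over $\operatorname{ins}(S)$. This form is symmetric and positive semidefinite. In the same way,
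$$\mathcal E_n(f)=\frac1{2nZ_n}\sum_{S\in\mathcal A_{n-1}}\sum_{c,c'}\frac{w(S+c)\,w(S+c')}{W(S)}\big(f(S+c)-f(S+c')\big)^2.$$
By (W3), $w(S+c)\ge w(S)/\kappa$ and $W(S)\le\Delta\kappa n\,w(S)$. To obtain (6), keep only the two orderings of a pair that attains $D(S)$. ∎

We now join any two states by a path of the chain. Write $A_j^+$ for the growth process of Definition 3.1 rooted at the last cell, and $A_j^-$ for the one rooted at the first cell.

**Definition 5.2** (Transfer path). Given $A,B\in\mathcal A_n$, place $B$ as in $A\oplus B$. Define
$$X_i=A^+_{n-i}\cup B^-_i\quad(0\le i\le n),\qquad S_i(A,B)=A^+_{n-i}\cup B^-_{i-1}\quad(1\le i\le n).$$

When both parts of one of these unions are non-empty, the union is their concatenation by Lemma 2.2(ii). So all these sets are animals, by (W1) and (W2). We have $X_0=A$ and $X_n=B$. Each of $X_{i-1}$ and $X_i$ is obtained from $S_i(A,B)$ by adding one cell. By the Cauchy–Schwarz inequality,
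$$\big(f(A)-f(B)\big)^2\le n\sum_{i=1}^nD\big(S_i(A,B)\big)^2.\tag{7}$$

**Lemma 5.3.** *Fix $1\le i\le n$ and $S\in\mathcal A_{n-1}$. Then*
$$\sum_{\substack{A,B\in\mathcal A_n\\ S_i(A,B)\text{ is a translate of }S}}w(A)w(B)\le\Delta\kappa^3n\,R_n^2\,Z_n\,w(S).$$

*Proof.* We may assume that the sum is not empty. Let $S'$ consist of the $n-i$ smallest cells of $S$, and let $S''=S\setminus S'$. By Lemma 2.2(i), every pair in the sum has $A^+_{n-i}$ a translate of $S'$ and $B^-_{i-1}$ a translate of $S''$. Applying Corollary 4.2 once for each rooting rule bounds the sum by
$$R_n^2\,w(S')\,w(S'')\,Z_i\,Z_{n-i+1}.$$
Either $S=S'\oplus S''$ or one of the two parts is empty. In both cases $w(S')w(S'')\le\kappa\,w(S)$. Finally, (1) gives
$$Z_iZ_{n-i+1}\le\kappa Z_{n+1}\le\Delta\kappa^2nZ_n.\qquad∎$$

*Proof of Theorem 1.2.* Using (7), Lemma 5.3 and (6) in this order,
$$\begin{aligned}
\operatorname{Var}_{\pi_n}f&=\frac1{2Z_n^2}\sum_{A,B\in\mathcal A_n}w(A)w(B)\big(f(A)-f(B)\big)^2\\
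&\le\frac{\Delta\kappa^3n^3R_n^2}{2Z_n}\sum_{S\in\mathcal A_{n-1}}w(S)D(S)^2\\
&\le\tfrac12\Delta^2\kappa^6n^5R_n^2\;\mathcal E_n(f).
\end{aligned}$$
Hence $t_{\mathrm{rel}}\le n^{5\log_2n+C}$. By (2) and Lemma 2.5, $\pi_n(A)\ge e^{-Cn}$ for every $A\in\mathcal A_n$. The total variation bound follows from (3) after increasing $C$. ∎

## 6. The spectral gap of the grand canonical chain

Since $G(z)=\infty$ for $z>z_c$, we may write $z=(1-\varepsilon)z_c$ with $0\le\varepsilon<1$. For $\varepsilon>0$, Lemma 2.5 gives
$$z^rZ_r\le\kappa(1-\varepsilon)^r\qquad\text{and}\qquad G(z)\le\kappa/\varepsilon.\tag{8}$$
Let $\mathcal E_z$ be the Dirichlet form of the grand canonical chain.

**Proposition 6.1.** *If $0<\varepsilon<1$, then $\operatorname{gap}(z)>0$. If $0<\varepsilon\le1/2$, then $\operatorname{gap}(z)\ge\exp(-C\log^2(1/\varepsilon))$.*

*Proof.* Fix $f\in L^2(\mu_z)$. Write $\nabla_cf(S)=f(S+c)-f(S)$ and
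$$\mathcal D(f)=\sum_{S\in\mathcal A}\mu_z(S)\sum_{c\in\operatorname{ins}(S)}\big(\nabla_cf(S)\big)^2.$$
By (W3), every insertion has rate at least $\min\{1,z/\kappa\}$. So by reversibility,
$$\mathcal E_z(f)\ge\min\{1,z/\kappa\}\,\mathcal D(f).\tag{9}$$

Fix a rooting rule. We first compare an animal with its root cell. If $|A|=n$, the Cauchy–Schwarz inequality and $\sum_{r\ge1}r^{-2}\le2$ give
$$\big(f(A)-f(A_1)\big)^2\le2\sum_{j=1}^{n-1}(n-j)^2\big(f(A_{j+1})-f(A_j)\big)^2.$$
Sum this against $\mu_z$. Group the terms according to $r=n-j$ and the translation class of $(A_j,c_{j+1})$. The first bound of Proposition 4.1, together with (8), yields
$$\begin{aligned}
\sum_{A\in\mathcal A}\mu_z(A)\big(f(A)-f(A_1)\big)^2&\le\frac2{G(z)}\sum_{S\in\mathcal A}\ \sum_{c\in\operatorname{ins}(S)}\big(\nabla_cf(S)\big)^2\sum_{r\ge1}r^2z^{|S|+r}M(S,c,r)\\
&\le2\kappa H(\varepsilon)\,\mathcal D(f),
\end{aligned}\tag{10}$$
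where, for a suitable constant $C_1$,
$$H(\varepsilon)=\sum_{r\ge1}e^{C_1\log^2(2r)}(1-\varepsilon)^r<\infty.$$

Next we compare single cells, which form several translation classes in the bond case. Fix an animal $O$ with one cell. The animal $A_1\oplus O$ arises by adding one cell to $A_1$, and also by adding one cell to a translate of $O$. Every single-cell class has $\mu_z$-measure $z/G(z)$. Therefore
$$\big(f(A_1)-f(O)\big)^2\le\frac{4G(z)}z\,\mathcal D(f).\tag{11}$$
By (8), (10) and (11),
$$\operatorname{Var}_{\mu_z}f\le\sum_{A\in\mathcal A}\mu_z(A)\big(f(A)-f(O)\big)^2\le\Big(4\kappa H(\varepsilon)+\frac{8\kappa}{\varepsilon z}\Big)\mathcal D(f).$$
With (9), this shows that the gap is positive.

It remains to estimate $H$. Since $2r\le(2/\varepsilon)(1+\varepsilon r)$, we have
$$C_1\log^2(2r)\le2C_1\log^2(2/\varepsilon)+2C_1\log^2(1+\varepsilon r)\le2C_1\log^2(2/\varepsilon)+\frac{\varepsilon r}2+C.$$
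Using $(1-\varepsilon)^r\le e^{-\varepsilon r}$ and summing over $r$ gives $H(\varepsilon)\le\exp(C\log^2(1/\varepsilon))$ for $\varepsilon\le1/2$. In this range $z\ge z_c/2$, and the stated bound follows. ∎

**Proposition 6.2.** *For all sufficiently small $\varepsilon>0$, we have $\operatorname{gap}(z)\le C\varepsilon\log^4(1/\varepsilon)$. If $G(z_c)<\infty$, then $\operatorname{gap}(z_c)=0$.*

*Proof.* If $\varepsilon>0$, let $n=\lfloor1/\varepsilon\rfloor$. If $\varepsilon=0$, let $n\ge G(z_c)$ be an arbitrary large integer. In both cases $\varepsilon\le1/n$ and $G(z)\le2\kappa n$. It suffices to prove that $\operatorname{gap}(z)\le Cn^{-1}\log^4n$ when $n$ is large.

By Corollary 4.3, there is a positive integer $T\le C\log^2n$ such that
$$\mu_z(|A|=m)\ge e^{-T}\qquad\text{for }1\le m\le6n.$$
For large $n$, the integer $h=\lfloor n/T\rfloor$ is at least $n/(2T)$.

The intervals $[n,3n]$ and $[4n,6n]$ are disjoint, so one of them contains $|A|$ with probability at most $1/2$. Let $m_0$ be its midpoint, and put
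$$\rho(A)=\big||A|-m_0\big|,\qquad p_t=\mu_z(\rho\le th)\quad(0\le t\le T).$$
Then $p_0\ge e^{-T}$ and $p_T\le1/2$. Hence $p_{t+1}\le e\,p_t$ for some integer $0\le t<T$. For this $t$, define
$$f(A)=\min\big\{1,\ (t+1-\rho(A)/h)_+\big\}.$$

The function $f$ equals $1$ on $\{\rho\le th\}$, and its support has measure at most $1/2$. By the Cauchy–Schwarz inequality,
$$\operatorname{Var}_{\mu_z}f\ge\tfrac12\mu_z(f^2)\ge\tfrac12p_t.$$
A jump changes $f$ by at most $1/h$, and can change it only if it starts in $\{\rho\le(t+1)h\}$. On this set the total jump rate is at most $6n(\Delta+1)$. Thus
$$\mathcal E_z(f)\le3(\Delta+1)\,nh^{-2}p_{t+1}.$$
We conclude that $\operatorname{gap}(z)\le6e(\Delta+1)\,nh^{-2}\le Cn^{-1}\log^4n$. ∎

*Proof of Theorem 1.4.* Combine Propositions 6.1 and 6.2. ∎

## References

[1] D. J. Aldous. Mixing time for a Markov chain on cladograms. *Combin. Probab. Comput.* 9, 2000.

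[2] N. Berger, C. Kenyon, E. Mossel and Y. Peres. Glauber dynamics on trees and hyperbolic graphs. *Probab. Theory Related Fields* 131, 2005.

[3] A. Berretti and A. D. Sokal. New Monte Carlo method for the self-avoiding walk. *J. Stat. Phys.* 40, 1985.

[4] A. Blanca, S. Cannon and W. Perkins. Fast and perfect sampling of subgraphs and polymer systems. arXiv:2202.05907.

[5] S. Bravyi, L. Caha, R. Movassagh, D. Nagaj and P. W. Shor. Criticality without frustration for quantum spin-1 chains. *Phys. Rev. Lett.* 109, 2012.

[6] A. Caraceni and A. Stauffer. Polynomial mixing time of edge flips on quadrangulations. *Probab. Theory Related Fields* 176, 2020.

[7] P. Diaconis and D. Stroock. Geometric bounds for eigenvalues of Markov chains. *Ann. Appl. Probab.* 1, 1991.

[8] V. Féray and L. Teyssier. The Aldous chain on cladograms mixes in order $n^2$ steps. arXiv:2609.16955.

[9] U. Glaus. Monte Carlo test of dimensional reduction for branched polymers in three dimensions. *J. Phys. A* 18, 1985.

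[10] E. J. Janse van Rensburg. On the number of trees in $\mathbb Z^d$. *J. Phys. A* 25, 1992.

[11] E. J. Janse van Rensburg and N. Madras. A nonlocal Monte Carlo algorithm for lattice trees. *J. Phys. A* 25, 1992.

[12] M. Jerrum and A. Sinclair. Approximating the permanent. *SIAM J. Comput.* 18, 1989.

[13] D. A. Klarner. Cell growth problems. *Canad. J. Math.* 19, 1967.

[14] D. J. Klein. Rigorous results for branched polymer models with excluded volume. *J. Chem. Phys.* 75, 1981.

[15] G. F. Lawler and A. D. Sokal. Bounds on the $L^2$ spectrum for Markov chains and Markov processes: a generalization of Cheeger's inequality. *Trans. Amer. Math. Soc.* 309, 1988.

[16] D. A. Levin and Y. Peres. *Markov Chains and Mixing Times*, second edition. American Mathematical Society, 2017.

[17] H. P. Peters, D. Stauffer, H. P. Hölters and K. Loewenich. Radius, perimeter, and density profile for percolation clusters and lattice animals. *Z. Phys. B* 34, 1979.

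[18] D. Randall and A. Sinclair. Self-testing algorithms for self-avoiding walks. *J. Math. Phys.* 41, 2000.

[19] J. Schweinsberg. An $O(n^2)$ bound for the relaxation time of a Markov chain on cladograms. *Random Structures Algorithms* 20, 2002.

[20] W. A. Seitz and D. J. Klein. Excluded volume effects for branched polymers: Monte Carlo results. *J. Chem. Phys.* 75, 1981.

[21] D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *J. Comput. System Sci.* 26, 1983.

[22] A. D. Sokal and L. E. Thomas. Exponential convergence to equilibrium for a class of random-walk models. *J. Stat. Phys.* 54, 1989.

[23] P. H. W. van der Hoek, A. Rosa and R. Everaers. Amoeba Monte Carlo algorithms for random trees with controlled branching activity: efficient trial move generation and universal dynamics. arXiv:2406.19547.
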